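# Integral Stokes Data for Fano GIT Quotients and Their Zero Loci

Claude

*Autonomous unpublished manuscript*

**Abstract.** Dubrovin's conjecture and its non-semisimple extension predict that the Stokes data of the quantum connection are governed by K-theory. We prove this at the level of lattices for GIT quotients $V/\!/G$ and for the ambient cohomology of zero loci of convex bundles in them, under freeness and nefness hypotheses on the abelian quotient. For $V/\!/G$ itself, the Stokes basis is a $\mathbb Z$-basis of the K-group and the Stokes matrix is the Gram matrix of the Euler form. This applies, for example, to all fine Kronecker moduli spaces. The proof finds these varieties inside the coalescence locus of a toric variety.

## 1 Introduction and results

Dubrovin's conjecture [D], refined in [GGI, CDG2], predicts that the monodromy data of a semisimple quantum cohomology come from a full exceptional collection. Its analytic content is an integrality statement. The solutions singled out by their asymptotics at the irregular singularity should form a basis of the lattice that K-theory defines at the regular singularity. A version without semisimplicity was conjectured by Katzarkov, Kontsevich and Pantev [KKP] and sharpened by Sanda and Shamoto [SS].

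The known cases include:

- projective spaces and Grassmannians [Gu, U, CDG1, GGI, CDG2];
- weak Fano toric varieties [I2, I4], with the categorical statement for Fano ones in [FZ];
- Fano complete intersections in projective space [SS];
- quadrics [HK], and the recent families of [HKLS1, HKLS2].

We prove integrality uniformly for quotients by arbitrary connected reductive groups and for zero loci in them. Neither semisimplicity nor a torus action on the variety is assumed. The mechanism is coalescence. The Weyl group acts on the quantum cohomology of an associated toric variety, and the theory we want lives over its fixed locus, where eigenvalues collide. The Stokes decomposition stays integral through these collisions, and antisymmetrization then cuts out the required lattice.

Our results concern K-theory. Unlike several of the works above, we do not show that the classes we obtain lift to exceptional collections in the derived category. That part of the conjecture is not addressed.

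We first fix notation. For a smooth projective variety $X$, let $H^*(X)$ be the even cohomology and $K(X)$ the topological $K^0$-group modulo torsion, with Euler form $\chi$. With Euler field $\mathfrak E$ and grading operator $\mu$, the quantum differential equation at $\tau$ is
$$z^2\partial_zs=(\mathfrak E\star_\tau-z\mu)s.\tag{1.1}$$
Each $a\in K(X)_{\mathbb C}$ defines a solution $s_a$ through the class $\widehat\Gamma_X\operatorname{Ch}(a)$; see (2.2). We follow the conventions of [GGI].

A phase $\phi$ is *admissible* if $h(u)=\operatorname{Im}(e^{-\mathrm i\phi}u)$ separates the distinct eigenvalues $u$ of $\mathfrak E\star_\tau$. The *Stokes subspace* $A_u\subset K(X)_{\mathbb C}$ consists of those $a$ for which
$$e^{u/z}s_a(z)=O(e^{\varepsilon/|z|})\quad\text{for every }\varepsilon>0,\text{ as }z\to0\text{ on both rays }\arg z=\phi\pm\tfrac\pi2 .$$
We say that a lattice $K'\subset K(X)$ *splits* at $\tau$ if $K'=\bigoplus_u(K'\cap A_u)$ for every admissible $\phi$. A basis is *exceptional* if its Gram matrix is unitriangular.

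### 1.1 Results

Let $G$ be a connected reductive group with maximal torus $T$, Weyl group $W$ and character lattice $\Lambda$ of $T$. Let $V$ and $E$ be representations of $G$ with weights $w_i$ and $e_1,\dots,e_m$. Fix a character $\theta$ of $G$ such that $F=V/\!/_\theta G$ is nonempty. We assume:

- **(H1)** $T$ acts freely on its semistable locus in $V$, the complement of this locus has codimension at least two, and $Y=V/\!/_\theta T$ is projective.
- **(H2)** The classes $e_j$ and $c=\sum w_i-\sum e_j$ in $\Lambda=\operatorname{Pic}Y$ are nef.

Then $F$ is smooth and projective. Let $X\subset F$ be the zero locus of a transversal section of the bundle induced by $E$, so that $c$ restricts to $c_1(X)$. Let $H_{\rm amb}\subset H^*(X)$ be the image of $H^*(F)$, and let $K_{\rm amb}\subset K(X)$ be the image of the representation ring $R(G)$.

The *large radius domain* $\Omega\subset H_{\rm amb}$ consists of the points $t|_X+\tau$, where $\tau$ is small and $t\in\Lambda^W\otimes\mathbb C$ satisfies $\operatorname{Re}t\cdot d\ll0$ for all curve classes $d$ on $Y$.

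**1. Integrality of the Stokes decomposition** (Section 4).

**Theorem 1.1.** *The big quantum product on $H_{\rm amb}$ converges on $\Omega$, and $K_{\rm amb}$ splits at every point of $\Omega$. If $c$ is ample on $Y$, then $K_{\rm amb}$ also splits at every $\tau\in H^2_{\rm amb}$, in particular at $\tau=0$.*

This is the compatibility conjectured in [KKP], for the ambient part and over $\mathbb Z$. It applies to all Fano zero loci of Schur functors of dual tautological subbundles on Grassmannians. Among these are isotropic Grassmannians and the Fano varieties of linear spaces on general complete intersections of low degree.

**2. The monodromy data of $V/\!/G$** (Section 5).

**Theorem 1.2.** *Let $E=0$. The quantum cohomology of $F$ is semisimple on a dense open subset of $\Omega$. At every semisimple point of $\Omega$, coalescent or not, the normalized Stokes basis is $(s_{a_i})$ for a $\mathbb Z$-basis $(a_i)$ of $K(F)$. Hence the Stokes matrix is $(\chi(a_i,a_j))$, and the central connection matrix has columns*
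$$(2\pi)^{-\dim F/2}\,\widehat\Gamma_F\operatorname{Ch}(a_i).$$
*At an arbitrary point of $\Omega$, each lattice $K(F)\cap A_u$ has an exceptional basis.*

For example, let $F$ be the moduli space of stable representations of the Kronecker quiver with at least three arrows and a coprime dimension vector. Coprimality gives freeness, and all weights are repeated, which gives the codimension condition. The class $c$ is a positive multiple of $\theta$. So the theorem applies.

**3. Complete intersections** (Section 6). Here the restriction to ambient classes can be removed.

**Theorem 1.3.** *Let $E\ne0$ be a sum of characters of $G$ that are ample on $Y$. Suppose that $\dim X\ge1$ and that $c\cdot d\ge2$ for all curve classes $d$ on $Y$. Then the whole lattice $K(X)$ splits at every $\tau\in H^2_{\rm amb}$. For $u\neq0$, the lattice $K(X)\cap A_u$ has an exceptional basis.*

### 1.2 Plan of the paper

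Section 2 studies Stokes subspaces when eigenvalues collide or a Novikov variable tends to zero. Section 3 realizes the quantum connection of $X$ as a subquotient of a toric one. Sections 4–6 prove the three theorems.

Several ingredients have earlier sources. Taking Weyl anti-invariants is the abelian/nonabelian correspondence of [CKS], and for Grassmannians it underlies the arguments of [U, GGI]. The passage from a zero locus to the dual bundle is quantum Serre duality [CG, IMM]. The toric input is due to Iritani, and we use the coalescence theorem of [CDG1].

## 2 Stokes subspaces under coalescence

Let $Z$ be a smooth projective variety of dimension $n$. Write $M(q,\tau)=1+O(z^{-1})$ for the inverse of the fundamental solution defined by descendant invariants. Here $q$ denotes the Novikov variables. For $v\in H^*(Z)$ and $\lambda\in H^2(Z)$,
$$z\partial_vM=M\circ(v\star),\qquad D_\lambda M=M\circ(\lambda\star),\qquad\text{where }D_\lambda=\lambda+z\,q\partial_\lambda\tag{2.1}$$
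and $q\partial_\lambda(q^d)=(\lambda\cdot d)q^d$.

Suppose that $M$ converges near $(q,\tau)=0$, and let $\Omega_Z$ be the corresponding large radius domain. At $t+\tau\in\Omega_Z$, with $q=e^t$, put
$$s_a=(2\pi)^{-n/2}M(q,\tau)^{-1}z^{-\mu}z^{c_1(Z)}e^{-t}\,\widehat\Gamma_Z\operatorname{Ch}(a).\tag{2.2}$$
Here $\widehat\Gamma_Z=\prod\Gamma(1+\delta_i)$, the product being over the Chern roots of $TZ$, and $\operatorname{Ch}=\sum(2\pi\mathrm i)^k\mathrm{ch}_k$. These sections are flat in all variables, and by [I2, GGI]
$$\bigl(s_a(e^{-\pi\mathrm i}z),s_b(z)\bigr)=\chi(a,b).\tag{2.3}$$

The classical sectorial splitting theorem [Ba] gives the following facts.

- $K(Z)_{\mathbb C}=\bigoplus A_u$, and $\dim A_u$ is the multiplicity of $u$.
- The $A_u$ are locally constant in the admissible phase.
- On the ray $\arg z=\phi\pm\pi/2$, the growth rate of $s_a$ in $1/|z|$ is the maximum of $\mp h(u)$ over the nonzero components $a_u$ of $a$.

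By (2.3) it follows that
$$\chi(A_u,A_v)=0\qquad\text{if }h(u)<h(v).\tag{2.4}$$
At a semisimple point, $A_u$ is spanned by the normalized Stokes vectors with canonical coordinate $u$.

Let $\xi$ be an integral nef class, and write $t=t'+\xi\log Q$. Letting $Q\to0$ gives *boundary points* of $\Omega_Z$. At such a point we define $s_a$ by (2.2), with $t'$ in place of $t$ and with the limiting value of $q$. These sections still solve (1.1).

**Lemma 2.1.** *Let $p_0$ be a point of $\Omega_Z$ or a boundary point, and let $\phi$ be admissible at $p_0$. For $p\in\Omega_Z$ near $p_0$ at which $\phi$ is admissible,*
$$A_u(p_0)=\bigoplus_{u'\text{ near }u}A_{u'}(p).$$
*If $p_0$ is a boundary point, then $A_u(p_0)$ is stable under $\otimes\,\mathcal O(\xi)$.*

*Proof.* Fix a small $\delta>0$. Let $B^\pm(p)$ be the space of solutions that are $O(e^{(\mp h(u)+\delta)/|z|})$ on the ray $\arg z=\phi\pm\pi/2$. The right side of the claimed formula is $B^+(p)\cap B^-(p)$.

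In the variable $1/|z|$, the system (1.1) is asymptotically constant on each ray. For $p$ near $p_0$, its growth rates stay away from the threshold $\mp h(u)+\delta$. Thus $B^\pm(p)$ is the stable space of an exponential dichotomy, and it depends continuously on $p$ [Co].

Flatness in the parameters and Gronwall's inequality give, locally on $\Omega_Z$,
$$\|s_a(p',z)\|\le e^{C|p-p'|/|z|}\|s_a(p,z)\|.$$
So $B^\pm(p)$ is locally constant as a subspace of $K(Z)_{\mathbb C}$. This proves the lemma when $p_0\in\Omega_Z$.

Near a boundary point, these subspaces are therefore independent of $\log Q$. The shift $\log Q\mapsto\log Q-2\pi\mathrm i$ shows that they are stable under $\otimes\,\mathcal O(\xi)$. This operator is unipotent, so they are stable under its logarithm. Removing the factor $Q^{-\xi}$ from (2.2) therefore does not change them. Continuity at $Q=0$ finishes the proof. ∎

**Corollary 2.2.** *Suppose that at one semisimple point of $\Omega_Z$, for one phase, the normalized Stokes basis corresponds to a $\mathbb Z$-basis of $K(Z)$. Then this holds at all semisimple points and for all admissible phases. Moreover, $K(Z)$ splits at all points and boundary points. Each $K(Z)\cap A_u$ has an exceptional basis, which can be taken orthonormal at a semisimple point.*

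*Proof.* By [CDG1, Theorem 4.5], the monodromy data are constant near a semisimple coalescence point, and the Stokes entries between coalescing coordinates vanish. We may therefore start at a point with simple spectrum. The set of such points is connected and dense. Along it, and under rotation of $\phi$, the Stokes basis changes by mutations, permutations and signs [CDG1, Section 3]. These operations preserve the lattice. The remaining assertions follow from Lemma 2.1 and the same theorem of [CDG1]. ∎

**Theorem 2.3** (Iritani [I1], [I2, Theorem 4.11], [I4, Section 7]). *Let $Z$ be a smooth projective toric variety with nef $c_1$. Then $M$ converges near the origin, and the hypothesis of Corollary 2.2 holds.*

The basis in this theorem is given by the Lefschetz thimbles of the mirror potential.

## 3 Abelianization of the quantum connection

### 3.1 The toric variety

Let $\ell$ be the number of positive roots of $G$. Let $\omega$ be their product and $2\rho$ their sum, and put $e=\sum e_j$. We regard polynomials $p(\sigma)$ on $\mathfrak t=\operatorname{Lie}T$ as cohomology classes on $Y$, and invariant polynomials also as classes on $F$.

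By Martin's theorem [Ma], multiplication by $\omega$ identifies $H^*(F)$ with the anti-invariant part of $H^*(Y)$, and
$$\int_Y\omega^2y=(-1)^\ell|W|\int_Fy.$$

Let $\bar Y=\mathbb P_Y(\mathcal O\oplus E^\vee)$ be the projective bundle of lines, with hyperplane class $\xi$. It is toric, with weights $w_i$, $\xi$ and $\xi-e_j$. The class $\xi$ is nef, and so is $c_1(\bar Y)=c+(m+1)\xi$. Hence Theorem 2.3 applies to $\bar Y$. The group $W$ acts on $\bar Y$ by automorphisms.

The zero section $\nu\colon Y\to\bar Y$ has class $\Theta=\prod(\xi-e_j)$, and $\xi\Theta=0$. The projective bundle formula gives
$$\ker(\xi\cup)=\Theta H^*(Y),\qquad \ker\bigl(\otimes\,\mathcal O(\xi)-1\bigr)=\nu_*K(Y).\tag{3.1}$$
Thus $\iota(y)=\omega\Theta y$ is an isomorphism from $H^*(F)$ onto the anti-invariant part $\mathcal U$ of $\ker(\xi\cup)$. It satisfies
$$(\iota y,\iota y')=(-1)^{\ell+m}|W|\int_Xyy'.\tag{3.2}$$
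If $E=0$, read $\bar Y=Y$ and $\Theta=1$, and ignore $\xi$ and $Q$.

A rational curve in $F$ has a reduction to $T$ by Grothendieck's theorem. Its degree is then a quasimap class on $Y$, so it is effective. Hence (H2) makes $E$ convex on $F$. Let $M^E$ be the operator $M$ for the theory of $F$ twisted by the Euler class of $E$. Restriction to $X$ intertwines $M^E$ with the operator $M$ of $X$ on $H_{\rm amb}$; see [KiKP] and [I3, Section 2].

### 3.2 Hypergeometric series

Let $s=(s_a)$ be formal parameters. A series $I$ *lies on the cone* if $I=M(q,\tau)\Upsilon$, where $\tau\in H^*[[q,s]]$ and $\Upsilon\in H^*[z][[q,s]]$ equal $0$ and $1$ at the origin. Equivalently, $-zI(-z)$ lies on Givental's Lagrangian cone. By (2.1), the module $M(q,\tau)H^*[z][[q,s]]$ then contains the derivatives $z\partial_{s_a}I$ and is stable under the $D_\lambda$.

For polynomials $P_a(\sigma,z)$, put $P_s=\sum s_aP_a$ and
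$$I^Y(s)=\sum_dq^d\,e^{P_s(\sigma+dz,z)/z}\,I_d,\qquad I_d=\prod_i\frac{\prod_{l\le0}(w_i+lz)}{\prod_{l\le w_i\cdot d}(w_i+lz)}.$$
Define $I^{\bar Y}(s)$ in the same way.

**Lemma 3.1** (cf. [CG, CK]). *For a smooth projective toric variety with nef $c_1$, this series lies on the cone. Each Taylor coefficient in $s$ of its parameter $\tau(q,s)$ converges on a fixed neighbourhood of $q=0$.*

*Proof.* For $s=0$ this is Givental's mirror theorem [Gi]. The series satisfies $z\partial_{s_a}I=P_a(D,z)I$. Put $C_\lambda=\lambda+q\partial_\lambda\tau$. By (2.1), the series $M\Upsilon$ satisfies this equation if $\partial_{s_a}\tau=P_a(C,0)$, evaluated with the quantum product, and if $\Upsilon$ satisfies a linear equation polynomial in $z$. These equations can be solved order by order, one variable $s_a$ at a time, and convergence in $q$ is preserved. ∎

Write $\bar d$ for the restriction of $d$ to $\Lambda^W$. For a $W$-equivariant family of factors $R_d$, define an $H^*(F)$-valued series $[R_d]$ by
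$$\omega\,[R_d]=\sum_d(-1)^{2\rho\cdot d}\,q^{\bar d}\,\omega(\sigma+dz)\,R_d\,I_d .$$
Webb [We, Theorem 1.1.1] proved that $[1]$ is the small quasimap $I$-function of $F$. Zhou [Zh] proved that this $I$-function lies on the cone. Both results hold for every quotient satisfying (H1).

For a representation $U$ of $G$ with weights $f$, and for $k\ge1$, put
$$P_{U,k}=\sum_f\frac{z^{k+1}B_{k+1}(1+f/z)}{(k+1)!},$$
where $B_{k+1}$ is the Bernoulli polynomial. Let $\mathcal P$ be the span of these polynomials together with $1$, $z$ and $\Lambda^W$. Since $P_{U,k}|_{z=0}=\mathrm{ch}_{k+1}(U)$, the space $\mathcal P$ reduces modulo $z$ to all of $\mathbb C[\mathfrak t]^W$.

**Proposition 3.2.** *For $P_a\in\mathcal P$, the series*
$$I^E(s)=\Bigl[e^{P_s(\sigma+dz,z)/z}\prod_j\prod_{l=1}^{e_j\cdot d}(e_j+lz)\Bigr]$$
*lies on the cone of the $E$-twisted theory.*

This is a form of the big mirror theorem, proved in [CK] in the presence of a good torus action; see also [GZZ] for wall-crossing with light markings. We deduce it from the small mirror theorem.

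*Proof.* Let $\mathbf c=\exp\sum_{k\geq1} r_k\mathrm{ch}_k$ be a multiplicative class. Consider the two series
$$\Bigl[R_d\prod_f\prod_{l=1}^{f\cdot d}\mathbf c(f+lz)\Bigr]\qquad\text{and}\qquad\Bigl[R_d\exp\Bigl(z^{-1}\sum_kr_kP_{U,k}(\sigma+dz,z)\Bigr)\Bigr],\tag{3.3}$$
where $\prod_{l=1}^{-N}$ means $1/\prod_{l=-N+1}^{0}$. By the difference equation for Bernoulli polynomials, they differ by multiplication by the quantum Riemann–Roch operator of $(\mathbf c,U)$. So the first lies on the $(\mathbf c,U)$-twisted cone if and only if the second lies on the untwisted cone; see [CG] and [CCIT, Section 4].

Take representations $U_1,\dots,U_k$ whose weights are ample on $Y$. Consider
$$\mathbb P\Bigl(\mathcal O\oplus\bigoplus_b U_b^\vee\otimes\mathcal O(-\lambda_b)\Bigr)\longrightarrow F\times(\mathbb P^N)^k,$$
where the $\lambda_b$ are the hyperplane classes of the factors $\mathbb P^N$. This is a quotient satisfying (H1), so the theorems of Webb and Zhou apply to it.

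Keep only the curve classes that have degree zero on the $\lambda_b$ and on the relative hyperplane class. Nonconstant curves in these classes lie in the zero section. Restricting to that section shows that
$$\Bigl[\prod_b\prod_{f\text{ weight of }U_b}\ \prod_{l=0}^{f\cdot d-1}(-\lambda_b-f-lz)\Bigr]$$
lies on the cone of $F$ twisted by the inverse equivariant Euler class of $\bigoplus U_b^\vee$, modulo the $\lambda_b^{N+1}$. Since $N$ is arbitrary and the coefficients are polynomial in the $\lambda_b$, this holds exactly.

Put $\epsilon_b=1/\lambda_b$ and absorb powers of $-\lambda_b$ into $q$. We obtain the first series in (3.3), with $R_d=1$ and with the class $\mathbf c(x)=(1-\epsilon_bx)^{-1}$ on $U_b^\vee$. So the second series lies on the untwisted cone.

If a representation is repeated, its parameters $r_k$ become $(k-1)!\sum_b\epsilon_b^k$. With enough repetitions, these power sums are algebraically independent up to any given order. The conclusion therefore holds for independent parameters $r_k$.

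Now $P_{U\otimes\theta^{-N},k}$ is polynomial in $N$. So every $P_{U,k}$ is a linear combination of polynomials attached to representations with anti-ample weights. The remaining generators of $\mathcal P$ are handled by the string equation, scaling and the divisor equation. This proves the proposition for $E=0$.

Finally, apply (3.3) in the other direction, with $U=E$, $\mathbf c(x)=1+x/\lambda$ and $R_d=e^{P_s(\sigma+dz,z)/z}$. After rescaling $q$, this gives the statement for the equivariant Euler class of $E$. By convexity we may then set $\lambda=0$. ∎

### 3.3 The anti-invariant subconnection

Let $\bar M$ be the operator $M$ of $\bar Y$. A curve class on $\bar Y$ is a pair $(d,k)$, where $k\ge0$ is its degree on $\xi$. Specialize the Novikov variables by
$$\bar q^{(d,k)}=\begin{cases}(-1)^{(2\rho+e)\cdot d}\,q^{\bar d},&k=0,\\0,&k>0.\end{cases}\tag{3.4}$$
This specialization is $W$-invariant, because $g\rho-\rho\in\Lambda$ for $g\in W$.

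**Proposition 3.3.** *For small $q$ and small $\bar\tau\in H^*(\bar Y)^W$, there is a holomorphic map $\kappa(q,\bar\tau)\in H^*(F)$, submersive in $\bar\tau$, such that*
$$\bar M(\bar q,\bar\tau)\circ\iota=\iota\circ M^E(q,\kappa(q,\bar\tau)).$$
*In particular, $M^E$ converges near the origin.*

*Proof.* On this locus $\bar M$ commutes with $W$. By (2.1) it also commutes with $\xi\cup$, since only curves of $\xi$-degree zero contribute. So $\bar M$ preserves $\mathcal U$, and so does $v\star$ for every invariant $v$.

Define $\kappa$ by $\bar M\iota(1)=\iota(1+\kappa/z+\cdots)$. Then $\iota(\partial_v\kappa)=v\star\iota(1)$. At the origin, the map $v\mapsto v\star\iota(1)$ is onto $\mathcal U$, so it is onto nearby. Thus $\kappa$ is a submersion.

If $\partial_v\kappa=0$, then $v\star$ kills $\iota(1)$. By commutativity and associativity it then kills all of $\mathcal U$. So $\bar M\iota$ is constant on the fibres of $\kappa$, and $\bar M\iota=\iota M'(q,\kappa)$ for some holomorphic $M'$. It remains to show that $M'=M^E$.

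Choose homogeneous $P_a\in\mathcal P$ whose reductions modulo $z$ give a basis of $H^*(F)$. Since $\xi\Theta=0$,
$$\prod_j\prod_{l=0}^{e_j\cdot d}(\xi-e_j-lz)=(-1)^{e\cdot d}\,\Theta\prod_j\prod_{l=1}^{e_j\cdot d}(e_j+lz).$$
Comparing terms, we obtain under (3.4)
$$(\omega\Theta P_a)(D,z)\,I^{\bar Y}(s)=\iota\bigl(z\partial_{s_a}I^E(s)\bigr).\tag{3.5}$$

By Lemma 3.1, the left side of (3.5) lies in $\bar M(\bar q,\bar\tau(q,s))H^*(\bar Y)[z][[q,s]]$. Here $\bar\tau(q,s)$ is $W$-invariant by symmetry. By Proposition 3.2, the right side lies in $\iota M^E(q,\tau(q,s))H^*(F)[z][[q,s]]$.

At $q=s=0$, the series (3.5) form a basis of $\mathcal U[z]$. Working order by order in $(q,s)$, for each $y\in H^*(F)$ we can therefore find a combination of them, with coefficients in $\mathbb C[z][[q,s]]$, of the form $\iota(y)+O(z^{-1})$. Since $\bar M$ and $M^E$ are both $1+O(z^{-1})$, this combination equals both $\bar M\iota(y)$ and $\iota M^Ey$.

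Taking $y=1$ gives $\kappa(q,\bar\tau(q,s))=\tau(q,s)$. The map $s\mapsto\tau(q,s)$ is formally invertible, because its linear part at the origin is $\sum s_aP_a(\sigma,0)$. Hence $M'=M^E$. ∎

## 4 Integrality of the Stokes decomposition

Let $t\in\Lambda^W\otimes\mathbb C$ and $q=e^t$. The specialization (3.4) is the boundary point of $\Omega_{\bar Y}$ given by
$$t'=t-2\pi\mathrm i\rho+\pi\mathrm ie,\qquad Q=0,\qquad\bar\tau\in H^*(\bar Y)^W.\tag{4.1}$$
Let $\bar s_a$ be the sections (2.2) at this point.

Define the *dot action* of $W$ on $K(\bar Y)$ by $g\cdot a=g(a)\otimes\mathcal O(g\rho-\rho)$. Formula (2.2) gives $g\,\bar s_a=\bar s_{g\cdot a}$. So the dot action preserves every Stokes subspace. Put
$$\mathcal A=\sum_{g\in W}\operatorname{sgn}(g)\,g\cdot{},\qquad\Delta=\prod_{\alpha>0}\bigl(1-\mathcal O(-\alpha)\bigr).$$
The group $K(Y)$ is generated by line bundles, so Weyl's character formula gives
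$$\mathcal A\bigl(\nu_*K(Y)\bigr)=\nu_*\bigl(\Delta\,R(G)\bigr).\tag{4.2}$$

For $b\in R(G)$, define $s^E_b$ by (2.2) at $t+\kappa(q,\bar\tau)$, using $M^E$, the dimension of $X$, the class $c$, and the class $\widehat\Gamma_F/\prod\Gamma(1+e_j)$. Its restriction to $X$ is the section $s_{b|_X}$.

**Lemma 4.1.** *For $b,b'\in R(G)$,*
$$\bar s_{\nu_*(\Delta b)}=\mathrm i^{\ell+m}\,\iota(s^E_b),\qquad\chi\bigl(\nu_*(\Delta b),\nu_*(\Delta b')\bigr)=|W|\,\chi(b|_X,b'|_X).$$

*Proof.* We have $\widehat\Gamma_F=\prod\Gamma(1+w_i)/\prod_\alpha\Gamma(1+\alpha)$, with $\alpha$ running over all roots. The identity $\Gamma(1+x)\Gamma(1-x)=\pi x/\sin\pi x$ gives
$$e^{2\pi\mathrm i\rho}\,\widehat\Gamma_Y\operatorname{Ch}(\Delta)=(2\pi\mathrm i)^\ell\,\omega\,\widehat\Gamma_F,$$
$$e^{-\pi\mathrm ie}\prod_j\Gamma(1-e_j)\,\operatorname{Ch}(\nu_*\mathcal O)=\frac{(2\pi\mathrm i)^m\,\Theta}{\prod_j\Gamma(1+e_j)}.$$

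Since $\dim\bar Y=\dim X+2(\ell+m)$, the map $\iota$ intertwines the grading operators. It also intertwines multiplication by $c$ with multiplication by $c_1(\bar Y)$. Substituting these facts and Proposition 3.3 into (2.2) gives the first formula. The second follows from (2.3) and (3.2). ∎

*Proof of Theorem 1.1.* Convergence follows from Proposition 3.3. Every point of a sufficiently small $\Omega$ has the form $(t+\kappa(q,\bar\tau))|_X$. After a small change of $\phi$, we may assume that $\phi$ is also admissible at the point (4.1).

By Theorem 2.3 and Corollary 2.2,
$$K(\bar Y)=\bigoplus_u\bar K_u,\qquad\text{where }\bar K_u=K(\bar Y)\cap A_u .$$
Each $\bar K_u$ is stable under $\otimes\,\mathcal O(\xi)$ by Lemma 2.1. So the decomposition restricts to the kernel $\nu_*K(Y)$ in (3.1). Each $\bar K_u$ is also stable under $\mathcal A$. By (4.2),
$$\nu_*\bigl(\Delta R(G)\bigr)=\bigoplus_u\mathcal A\bigl(\bar K_u\cap\nu_*K(Y)\bigr).\tag{4.3}$$

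Let $b\in R(G)$. By (4.3) we can write $\nu_*(\Delta b)=\sum_u\nu_*(\Delta b_u)$, with $b_u\in R(G)$ and $\nu_*(\Delta b_u)\in\bar K_u$. By Lemma 4.1, $s_b^E=\sum s^E_{b_u}$, and each $s^E_{b_u}$ satisfies the growth condition for $u$. Restriction to $X$ preserves this condition. Hence $b|_X=\sum b_u|_X$ with $b_u|_X\in K_{\rm amb}\cap A_u$, and $K_{\rm amb}$ splits.

Now suppose that $c$ is ample. For $\tau\in H^2_{\rm amb}$ and real $r$, homogeneity gives
$$s_a(\tau+rc,e^rz)=e^{-r\mu}s_a(\tau,z).$$
So $\tau$ and $\tau+rc$ have the same Stokes subspaces. For $r\ll0$, the point $\tau+rc$ lies in $\Omega$. ∎

## 5 The monodromy data of $V/\!/G$

In this section $E=0$. We need a semisimple point of $Y$ on the Weyl-fixed locus.

**Lemma 5.1.** *Among the points (4.1) there is one at which the quantum cohomology of $Y$ is semisimple.*

*Proof.* Let the $P_a(\sigma)$ be a basis of the invariant polynomials of degree at most $3|W|$. By interpolation and averaging, their span realizes every $W_\sigma$-invariant $2$-jet at every point $\sigma\in\mathfrak t$. Fix a small $\bar q=e^{t'}$. By Lemma 3.1 we obtain an invariant parameter $\bar\tau(s)$ and a quantum cohomology algebra $\mathcal R$ over $\mathbb C[[s]]$. It is generated by the elements $C_\lambda$, because $H^*(Y)$ is generated by divisors.

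*Step 1: relations.* For each curve class $\delta$, the series $I^Y(0)$ satisfies the hypergeometric equation
$$\prod_{w_i\cdot\delta>0}\ \prod_{l=0}^{w_i\cdot\delta-1}(D_{w_i}-lz)\,I=\bar q^{\,\delta}\prod_{w_i\cdot\delta<0}\ \prod_{l=0}^{-w_i\cdot\delta-1}(D_{w_i}-lz)\,I .$$
Conjugate this equation by $e^{P_s(D)/z}$, write $I^Y(s)=\bar M\Upsilon$, and set $z=0$. This gives a relation among the $C_\lambda$. Taking $\delta$ with all $w_i\cdot\delta>0$ shows that the $C_{w_i}$ are invertible. So $\operatorname{Spec}\mathcal R$ is a closed subscheme of the formal scheme of solutions of
$$\prod_iw_i(\sigma)^{w_i\cdot\delta}=\bar q^{\,\delta}\,e^{\partial_\delta P_s(\sigma)}\qquad\text{for all }\delta.\tag{5.1}$$

At $s=0$ there are finitely many solutions. Indeed, since $c_1(Y)$ is nef, the equations attached to primitive collections are small perturbations of the Stanley–Reisner monomials by terms of no larger degree. They therefore have no common zero at infinity.

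Let $\sigma_0$ be one of these solutions. Near $\sigma_0$, the system (5.1) reads $d(f-P_s)=0$, where
$$\partial_\delta f=\log\Bigl(\bar q^{-\delta}\prod_i w_i^{w_i\cdot\delta}\Bigr)$$
and we take the branch vanishing at $\sigma_0$. The germ $f$ is invariant under $W_{\sigma_0}$.

*Step 2: $f-P_s$ is Morse for generic $s$* (cf. [Ro]). Let $\Sigma$ be the set of points near $\sigma_0$ with a given stabilizer $W'$. For $\sigma\in\Sigma$, being a critical point imposes $\dim\Sigma$ independent conditions on $s$. Subject to these conditions, the Hessian at $\sigma$ runs through all $W'$-invariant quadratic forms. Some of these forms are nondegenerate.

So the pairs $(\sigma,s)$ for which $\sigma$ is a degenerate critical point form a set of dimension less than the number of parameters $s$. This proves the claim.

It follows that $\mathcal R$ is étale over the fraction field of $\mathbb C[[s]]$. Hence the discriminant of the quantum cohomology of $Y$ does not vanish identically on the invariant parameters. ∎

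*Proof of Theorem 1.2.* The Kirwan map $R(G)\to K(F)$ is surjective [HL]. So $K_{\rm amb}=K(F)$, and $\chi$ is unimodular on this lattice by Poincaré duality.

Take a point as in Lemma 5.1. By Proposition 3.3,
$$v\star\iota(y)=\iota(\partial_v\kappa\star y).$$
So all quantum multiplications on $F$ are diagonalizable, and $F$ is semisimple at the corresponding point. Since $\kappa$ is a submersion, we may move the point slightly so that $F$ has simple spectrum there while $Y$ remains semisimple. Theorem 1.1 then gives
$$K(F)=\bigoplus_u\mathbb Za_u,\qquad a_u\in A_u .$$

By Corollary 2.2, each $\bar K_u$ has an orthonormal basis, so $\chi$ is positive definite on it. Lemma 4.1 then gives $\chi(a_u,a_u)>0$. The Gram matrix of the $a_u$ is triangular by (2.4), and it has determinant $\pm1$. Therefore $\chi(a_u,a_u)=1$ for every $u$.

By (2.3), $s_{a_u}$ is then the normalized Stokes vector up to sign. Corollary 2.2, applied to $F$, gives the remaining assertions. The formulas for the Stokes and connection matrices follow from (2.2) and (2.3), as in [GGI]. ∎

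## 6 Complete intersections

*Proof of Theorem 1.3.* By homogeneity we may assume that $\tau=t|_X$ lies in $\Omega$. Use the point (4.1) with $\bar\tau=0$. The coefficient of $q^{\bar d}$ in $\kappa(q,0)$ is a class of complex degree $1-c\cdot d<0$. So $\kappa(q,0)=0$, and this point corresponds to $\tau$.

*Step 1: the nonzero eigenvalues.* Since the $e_j$ are ample, every nonconstant curve in $\bar Y$ of $\xi$-degree zero lies in the zero section. That section is disjoint from a divisor of class $\xi$. So at $Q=0$ the quantum product on $\xi H^*(\bar Y)$ is the cup product, and solutions with values in this subspace belong to $A_0$.

Let $a\in\bar K_u$ with $u\neq0$. The class $a\otimes\mathcal O(\xi)-a$ lies in $A_u$ by Lemma 2.1. Its section takes values in $\xi H^*(\bar Y)$, so the class also lies in $A_0$. It is therefore zero, and $\bar K_u\subset\nu_*K(Y)$ by (3.1).

The variety $\bar F=\mathbb P_F(\mathcal O\oplus E^\vee)$ is a quotient by $G\times\mathbb C^*$ with abelian quotient $\bar Y$. It satisfies (H1) and (H2) for the zero bundle. By Lemma 2.1 and Lemma 4.1 applied to $\bar F$, the lattice $\mathcal A\bar K_u$ with the form $\chi/|W|$ is a sum of Stokes lattices of $\bar F$ at nearby points. By Theorem 1.2 it has an exceptional basis.

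Lemma 4.1 and (4.3) identify this lattice isometrically with $K_u:=K_{\rm amb}\cap A_u$. Thus $K_u$ has an exceptional basis for every $u\ne0$.

*Step 2: the primitive classes.* By the Lefschetz theorems, $H^*(X)=H_{\rm amb}\oplus H_{\rm prim}$ is an orthogonal decomposition, and $H_{\rm prim}$ lies in the middle degree. The operator $c_1\star$ preserves $H_{\rm amb}$, hence also $H_{\rm prim}$.

Its classical part raises degree, and its quantum part lowers degree because $c\cdot d\geq2$. So it vanishes on $H_{\rm prim}$, as does $\mu$. Solutions with values in $H_{\rm prim}$ are therefore constant and belong to $A_0$. Consequently $A_u=K_u\otimes\mathbb C$ for $u\neq0$.

*Step 3: the whole lattice.* Write $a\in K(X)$ as $\sum a_u$ with $a_u\in A_u$. Suppose that $u\neq0$ has the largest value of $h$ among the nonzero components. Then (2.4) gives
$$\chi(a_u,b)=\chi(a,b)\in\mathbb Z\qquad\text{for all }b\in K_u .$$
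Since $K_u$ is unimodular, $a_u\in K_u$. If instead $u\ne0$ has the smallest value of $h$, the same argument applies with $\chi(b,a)$.

Subtracting such components one at a time leaves only $a_0$, which therefore lies in $K(X)$. Hence $K(X)$ splits, and $K(X)\cap A_u=K_u$ for $u\ne0$. ∎
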